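\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,times}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\qed}{\hfill{\bf q.e.d.}\medskip}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\sketch}{\noindent{\bf Sketch of Proof: }}
\newcommand{\lead}[1]{\medskip\noindent{\bf #1:}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dehn}{\operatorname{Dehn}}

\begin{document}

\title{Finitely many families of scissors congruent tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, up to similarity, the Euclidean tetrahedra that are scissors congruent to a cube form finitely many one-parameter families together with finitely many sporadic examples. The list is effectively computable, and it contains every tetrahedron that tiles space. We also prove that the pairs of scissors congruent tetrahedra form finitely many algebraic families, and that a scissors class other than that of a cube contains a uniformly bounded number of tetrahedra. All three results come from a bound on the size of the integer relations among dihedral angles that are needed to make a Dehn invariant vanish. The main tool is the pair of ideal octahedra that Doyle and Leibon attach to a tetrahedron, which we use at every place of a number field.
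\end{abstract}

\section{Introduction}\label{int}

Which tetrahedra can be cut into finitely many polyhedra and reassembled into a cube? Hill \cite{Hi} found three one-parameter families in 1895, and Dehn \cite{De} showed that the regular tetrahedron is not an example. Isolated examples were added one by one over the following decades (see the tables in Boltianskii \cite{Bo}). The question includes a necessary condition for the much older problem of which tetrahedra fill space (see Senechal \cite{Se}).

The problem splits into six cases, according to the dimension, from $0$ to $5$, of the $\Q$-span of the dihedral angles in $\R/\pi\Q$. Kedlaya, Kolpakov, Poonen and Rubinstein \cite{KKPR} solved the case of dimension $0$, where there are two families and 59 sporadic tetrahedra. Chentouf and Sun \cite{CS} proved that there are finitely many examples of dimension $5$, and discovered two new families of dimension $2$. To our knowledge, no finiteness theorem was available in dimensions $1$ through $4$.

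In this paper we prove finiteness in all cases at once, and we do the same for scissors congruences between two tetrahedra. Our starting point is an idea from the work of Doyle and Leibon \cite{DL} on hyperbolic volume. (See section \ref{pair} below.)

\subsection{Relations among Dihedral Angles}

The results all rest on one theorem about integer relations. We first set up the notation needed to state it.

\subsubsection{Scissors Congruence}\label{sc}

Unless we call it generalized, a tetrahedron $T$ is Euclidean, nondegenerate and labeled. We write $V$ for its volume, $l=(l_e)\in\R^6$ for its edge lengths, and $\theta=(\theta_e)\in(0,\pi)^6$ for its \emph{exterior} dihedral angles. Its Dehn invariant is
\[ \Dehn(T)=\sum_e l_e\otimes\theta_e\ \in\ \R\otimes_\Z(\R/\pi\Z). \]
By the theorems of Dehn \cite{De} and Sydler \cite{Sy}, two polyhedra are scissors congruent if and only if their volumes and their Dehn invariants agree. We call $T$ \emph{rectifiable} if it is scissors congruent to a cube, that is, if $\Dehn(T)=0$.

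A \emph{relation} is an integer vector $\chi$ with $\chi\cdot\theta\in\pi\Z$. Since tensoring with $\R$ is exact, $\Dehn(T)=0$ if and only if $l$ is a real linear combination of relations. On its face this describes the rectifiable tetrahedra as an infinite union of algebraic pieces, one for each lattice of relations.

\subsubsection{The Pair of Octahedra}\label{pair}

Doyle and Leibon trade a hyperbolic tetrahedron for two ideal octahedra. Each octahedron consists of four ideal tetrahedra around an axis, and the condition that these close up is a quadratic equation whose two roots govern the two octahedra. In this way the six angles are replaced by two groups of four numbers. The construction continues to make sense for generalized tetrahedra.

We use the form of this construction that starts from edge lengths. Consider eight \emph{circuits} in the edge graph of $T$: the four triangles, the three quadrilaterals, and the empty circuit $\emptyset$. For a circuit $k$, let $u_k\in\{0,1\}^6$ be its indicator vector and $p_k=u_k\cdot l$ its perimeter. Let $\eps_k=1$ for the triangles and $\eps_k=-1$ for the other four circuits. Every edge lies on two triangles and two quadrilaterals, so
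\begin{equation}\label{bal}
\sum_k\eps_k=0,\qquad \sum_k\eps_kp_k=0 .
\end{equation}
We also write $a_1,\dots,a_4$ for the perimeters of the triangles, $b_1,b_2,b_3$ for those of the quadrilaterals, and $b_0=0$. Put
\[ A(s)=\prod_{i=1}^4(s-a_i),\qquad B(s)=\prod_{j=0}^3(s-b_j). \]
Four ideal tetrahedra with shape parameters $(s-a_i)/(s-b_{i-1})$ close up into an octahedron when $A(s)=B(s)$. By (\ref{bal}) this equation is quadratic. With $s_\pm$ its roots, the two octahedra are compared by the eight numbers
\begin{equation}\label{xk}
x_k=\frac{s_+-p_k}{s_--p_k}.
\end{equation}
In section \ref{oct} we see that each $e^{2i\theta_e}$ is a monomial in the $x_k$. So the lengths are additive in eight points on a line, and the angles are multiplicative in the images of the same points under one M\"obius map.

\lead{Comment} This trigonometry is not new. For hyperbolic tetrahedra the edge length version of the quadratic goes back to Murakami and Ushijima \cite{MU}. Rudenko \cite{Ru} proved that the eight perimeters are projectively equivalent to eight exponentials of angle sums, and in the non-Euclidean case he expressed the equivalence through the two roots. Our contribution begins with lemma \ref{flat}.

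\subsubsection{Short Relations Suffice}

\begin{theorem}\label{main}
For each $t\ge1$ there is an effectively computable constant $C(t)$ with the following property. Let $T_1,\dots,T_t$ be tetrahedra of equal volume, and let $\sigma_j=\pm1$ be signs with $\sum_j\sigma_j\Dehn(T_j)=0$. Let $l\in\R^{6t}$ list the edge lengths, and let $\theta\in\R^{6t}$ list the signed angles $\sigma_j\theta_e(T_j)$. Then $l$ is a real linear combination of vectors $\chi\in\Z^{6t}$ such that
\[ \chi\cdot\theta\in\pi\Z\qquad\text{and}\qquad|\chi|\le C(t). \]
\end{theorem}
\sketch
The full proof occupies sections \ref{con} and \ref{der}. We allow complex edge lengths and fix the volume. If the edges are long for some absolute value, then the tetrahedron is nearly flat. The octahedra show that some short monomials in the $e^{2i\theta_e}$ are then close to $1$, and that $l$ is close to the span of their exponents. On the other hand, algebraic numbers tied by a long multiplicative relation can seldom be simultaneously close to $1$. Summing over the places of a number field, we find that $l$, taken modulo the short relations, has height $O(1+\log N)$, where $N$ is the covolume of the lattice of relations. The Schl\"afli formula makes one relation redundant, which bounds the degree of the relevant field by a power of $N$ less than $1$. A theorem of Delsinne shows that these two bounds are incompatible when $N$ is large.
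\qed

\lead{Comment} The comparison of $N$ with a power of $\log N$ is also the mechanism in \cite{CS}, where it is credited to Dill and Habegger. In that case $l$ is a rational vector up to scale, so the height bound is immediate. Related finiteness theorems for tangencies with algebraic subgroups are in \cite{MM,ASZ}. Approximating a long relation by a short vector is a standard device for bounding heights (see Habegger \cite{Ha}), and playing a degree bound against a Lehmer-type bound is the method of Bombieri, Masser and Zannier \cite{BMZ}.

\subsection{Scissors Classes of Tetrahedra}

Each $e^{2i\theta_e}$ is a rational function of $l$ and $iV$. So theorem \ref{main} turns the vanishing of a Dehn invariant into a finite list of algebraic alternatives. We now describe their solutions.

\subsubsection{The Class of the Cube}

\begin{theorem}\label{cube}
In the five-dimensional space of tetrahedra up to similarity, the rectifiable tetrahedra form a closed semialgebraic set of dimension one, defined over $\Q$. Thus they consist of finitely many arcs of algebraic curves and finitely many further points, and there is an algorithm that lists them.
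\end{theorem}
\sketch
Only the dimension needs a new argument, which is given in section \ref{dim}. A two-parameter family would be a convex polygon in a plane of angle vectors, or in a projective plane of length vectors. We examine the flat tetrahedra along its sides and find that no such polygon exists.
\qed

\begin{corollary}
Up to similarity, the tetrahedra whose congruent copies tile $\R^3$, face-to-face or not, lie on finitely many algebraic curves.
\end{corollary}
\proof
Debrunner \cite{Deb} proved that a polyhedron that tiles $\R^3$ is scissors congruent to a cube. Apply theorem \ref{cube}.
\qed

\lead{Comment} We have not computed $C(1)$ or run the algorithm, and we do not claim that the examples collected in \cite{CS} are all there are. What we prove is that the classification is finite and computable.

\subsubsection{The Other Classes}

Roberts \cite{Ro} observed that the Regge symmetries produce twelve tetrahedra in the scissors class of a generic one. The next theorem limits all other coincidences of this kind.

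\begin{theorem}\label{classes}
The pairs of scissors congruent tetrahedra form an effectively computable closed semialgebraic subset of the space of all pairs. Moreover, there is an effectively computable absolute constant $C$ such that a tetrahedron that is not rectifiable is scissors congruent to at most $C$ tetrahedra, up to isometry.
\end{theorem}
\sketch
The first statement is the case $t=2$ of theorem \ref{main}. For the second, we show in section \ref{rig} that an algebraic curve of tetrahedra with constant volume and constant Dehn invariant has Dehn invariant zero. The reason is that the tetrahedra become flat at the points at infinity of the complex curve.
\qed

In particular, the classes of cubes are the only scissors classes that contain infinitely many tetrahedra.

\section{Constructions}\label{con}

In this section we relate the octahedra to the dihedral angles, extend them to an algebraic variety of generalized tetrahedra, and study them near infinity on that variety.

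\subsection{The Octahedra and the Angles}\label{oct}

Let $c$ be the coefficient of $s^2$ in $A-B$, and let $\Delta$ be the discriminant of this quadratic. Two adjacent edges lie on one common triangle and one common quadrilateral, while two opposite edges lie on two common quadrilaterals. Hence
\[ c=\tfrac12\Big(\sum b_j^2-\sum a_i^2\Big)=2(l_{12}l_{34}+l_{13}l_{24}+l_{14}l_{23}). \]
The twelve inequalities $a_i<b_j$, $j\ge1$, are exactly the triangle inequalities for the four faces.

\begin{lemma}\label{trig}
For a tetrahedron we have $\Delta=-576V^2$. Let $s_+$ be the root of $A-B$ in the upper half plane, and let $\phi_k=\arg(s_+-p_k)\in(0,\pi)$. Then
\begin{equation}\label{angles}
\theta=\sum_{\text{triangles }k}\phi_k\,u_k+\sum_{\text{quadrilaterals }k}(\pi-\phi_k)\,u_k .
\end{equation}
\end{lemma}
\proof
We treat the edge $12$. Put $d=l_{12}$, $f=l_{34}$,
\[ P=l_{13}+l_{23},\quad Q=l_{13}-l_{23},\quad P'=l_{14}+l_{24},\quad Q'=l_{14}-l_{24}, \]
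and $r=s-(P+P')/2$. Write $A=A_1A_0$ and $B=B_1B_0$, where the index $1$ collects the circuits through the edge $12$:
\begin{align*}
A_1&=(r-d)^2-\tfrac14(P-P')^2, & B_1&=(r-d-f)^2-\tfrac14(Q-Q')^2,\\
A_0&=(r-f)^2-\tfrac14(Q+Q')^2, & B_0&=r^2-\tfrac14(P+P')^2 .
\end{align*}
A solution of $A_1=yB_1$ and $B_0=yA_0$ gives a root of $A-B$. For $y\ne1$, the difference of these two equations and the second equation are respectively equivalent to
\begin{align}
2d\,[(1-y)r+yf]&=d^2+PP'-y(d^2+QQ'),\label{lin}\\
[(1-y)r+yf]^2&=yf^2+\tfrac14(1-y)\big((P+P')^2-y(Q+Q')^2\big).\notag
\end{align}
Eliminating the bracket gives $q(y)=q_2y^2+q_1y+q_0=0$, where
\begin{gather*}
q_2=(d^2-Q^2)(d^2-Q'^2)>0,\qquad q_0=(P^2-d^2)(P'^2-d^2),\\
q_1=d^2(P^2+Q^2+P'^2+Q'^2)-2d^4-2PQP'Q'-4d^2f^2 .
\end{gather*}

Use cylindrical coordinates about the line $12$, centered at the midpoint of the edge. Vertex $3$ has axial coordinate $\xi=PQ/2d$ and radius $\rho$, where
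\[ 4(\xi^2+\rho^2)=P^2+Q^2-d^2,\qquad 4d^2\rho^2=(P^2-d^2)(d^2-Q^2). \]
The same holds with primes for vertex $4$. Also
\[ f^2=(\xi-\xi')^2+\rho^2+\rho'^2+2\rho\rho'\cos\theta_{12},\qquad 6V=d\rho\rho'\sin\theta_{12}. \]
It follows that $q_1=-8d^2\rho\rho'\cos\theta_{12}$ and $q_0q_2=(4d^2\rho\rho')^2$. So the roots of $q$ are
\[ y_\pm=\frac{4d^2\rho\rho'}{q_2}\,e^{\pm i\theta_{12}} . \]
They determine complex conjugate roots $s_\pm$ of $A-B$ through (\ref{lin}). With $g=PP'-QQ'-2df$, that equation says that $s-g/(2d(1-y))$ does not depend on $y$. Since $q_2(1-y_+)(1-y_-)=q(1)=gc$, we get
\[ c\,(s_+-s_-)=\frac{q_2(y_+-y_-)}{2d}=24\,iV . \]
This gives $\Delta$, and shows that $s_+$ is the root in the upper half plane.

Finally $y_+=A_1(s_+)/B_1(s_+)$, so $\theta_{12}$ is congruent modulo $2\pi$ to the sum of $\eps_k\phi_k$ over the circuits through $12$. This sum lies in $(-2\pi,0)$ because $a_i<b_j$ for $j\ge 1$. Hence it equals $\theta_{12}-2\pi$, which is (\ref{angles}).
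\qed

\subsection{Generalized Tetrahedra}\label{gen}

We define the affine variety of \emph{generalized tetrahedra}, over $\Q$, by
\[ \cT=\{\,l\in\CC^6:\ \Delta=1,\ c\ne0,\ a_i\ne b_j\text{ for }1\le i\le4,\ 0\le j\le3\,\}. \]
On $\cT$ we label the roots of $A-B$ so that $c(s_+-s_-)=1$. They are regular functions, and they never equal any $p_k$, because $A$ and $B$ have no common root. So (\ref{xk}) defines units $x_k$ on $\cT$, and $\prod x_k^{\eps_k}=1$. We define units $z_e$ by
\[ z^\chi=\prod_e z_e^{\chi_e}=\prod_kx_k^{\,\eps_k(u_k\cdot\chi)}\qquad(\chi\in\Z^6). \]
A tetrahedron gives a point of $\cT$ once its lengths are multiplied by $i(24V)^{-1/3}$. By lemma \ref{trig}, $z_e=e^{2i\theta_e}$ at this point.

For $s=s_\pm$ we have $\prod(s-p_k)^{\eps_k}=1$. Together with (\ref{bal}) this gives
\[ \sum_k\eps_kp_k\,d\log(s-p_k)=s\sum_k\eps_k\,d\log(s-p_k)-\sum_k\eps_k\,d(s-p_k)=0 . \]
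Subtracting the two cases, we obtain the Schl\"afli formula
\begin{equation}\label{sch}
\sum_e l_e\,d\log z_e=0 .
\end{equation}

\lead{Several Tetrahedra} Fix $t$ and the signs $\sigma_j$, put $n=6t$, and let $\cX=\cT^t\subset\CC^n$. We again write $l$ for a point of $\cX$. We write $z$ for the list of all $n$ units, with those of the $j$th factor raised to the power $\sigma_j$. Equation (\ref{sch}) holds on $\cX$. We let $\cS\subset\Z^n$ be the finite set of vectors with all entries in $[-4,4]$.

\lead{Null Subvarieties} For a closed irreducible subvariety $Z\subset\cX$, possibly a point, put
\[ \Lambda(Z)=\{\chi\in\Z^n: z^\chi=1\text{ on }Z\},\qquad \Gamma(Z)=\{\chi\in\Z^n: z^\chi\text{ is constant on }Z\}. \]
We write $\Q\Lambda$, $\R\Lambda$ and $\CC\Lambda$ for linear spans, and call $Z$ \emph{null} if $Z\subset\CC\Lambda(Z)$. A point is null if and only if $\sum l_e\otimes z_e=0$ in $\CC\otimes_\Z\CC^*$. Tetrahedra of equal volume are all rescaled by the same factor, so they give a null point if and only if $\sum\sigma_j\Dehn(T_j)=0$.

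For a subgroup $\Lambda\subset\Z^n$, every irreducible component of
\[ \cN(\Lambda)=\{\,l\in\cX\cap\CC\Lambda:\ z^\chi=1\text{ for all }\chi\in\Lambda\,\} \]
is null. Each null point lies on a maximal null subvariety $Z$. Such a $Z$ is a component of $\cN(\Lambda(Z))$, and so is defined over $\Qb$.

\subsection{Nearly Flat Tetrahedra}

A flat tetrahedron with nondegenerate faces has all its angles equal to $0$ or $\pi$, so its Dehn invariant vanishes. The following lemma is a quantitative form of this remark that covers every way of degenerating. In it we take $t=1$, and use the maximum norm on vectors.

\begin{lemma}\label{flat}
Let $K$ be an algebraically closed field of characteristic zero, with a non-archimedean absolute value that is trivial on $\Q$. Let $l\in\cT(K)$ and $L=\max|l_e|$. Then $L\ge1$, and $l$ is within distance $L^{-1/2}$ of the $K$-span $\Pi$ of
\[ \{\chi\in\cS:\ |z^\chi-1|<1\}. \]
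\end{lemma}
\proof
Since $\Delta=1$, we have $L\ge1$. We may assume that $L>1$. Put $\delta=L^{-1/2}$ and $D=|s_+-s_-|=1/|c|$, and write $\alpha\approx\beta$ when $|\alpha/\beta-1|<1$.

\lead{Passing to Eight Coordinates} For $\nu\in K^8$ define $\chi(\nu)\in K^6$ by
\[ \chi(\nu)_e=\nu_k+\nu_{k'}-\nu_{k''}-\nu_\emptyset, \]
where $k,k'$ are the triangles through $e$ and $k''$ is the quadrilateral that misses $e$. Then $\chi(p)=2l$. In particular the set of the $p_k$ has diameter $L$. If $\sum\eps_k\nu_k=0$, then $u_k\cdot\chi(\nu)=2(\nu_k-\nu_\emptyset)$. If $\nu$ is also integral, it follows that $z^{\chi(\nu)}=\prod x_k^{2\eps_k\nu_k}$.

Let $\Pi'$ be the span of those $\nu\in\{0,\pm1\}^8$ with $\sum\eps_k\nu_k=0$ and $\prod x_k^{\eps_k\nu_k}\approx1$. It contains $\mathbf 1=(1,\dots,1)$, and $\chi(\Pi')\subset\Pi$. So it is enough to show that $p$ is within $\delta$ of $\Pi'$.

Call a set $I$ of circuits \emph{balanced} if $\sum_I\eps_k=0$, and call it a \emph{cluster} if $x_k\approx x_{k'}$ for all $k,k'\in I$. Using the generators of $\Pi'$ with two nonzero entries, we see that
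\begin{equation}\label{clus}
\text{a vector $\nu$ supported on a cluster is within }\Big|\sum\eps_k\nu_k\Big|\text{ of }\Pi'.
\end{equation}

\lead{A Residue Computation} Let $q\in K$ and $\delta<d\le D$, and suppose that $s_+$ or $s_-$ is at distance at most $d$ from $q$. Put $I=\{k:|p_k-q|<d\}$. We claim that
\begin{equation}\label{res}
I\text{ is balanced},\qquad\Big|\sum_{k\in I}\eps_kp_k\Big|\le\delta,\qquad\prod_{k\notin I}(q-p_k)^{\eps_k}\approx1 .
\end{equation}

Let $\|\cdot\|$ be the Gauss norm on $K(s)$ with center $q$ and radius $d$. It is multiplicative, with $\|s-\alpha\|=\max(d,|\alpha-q|)$. We use two standard facts about a rational function $f$. First, $\|f'\|\le\|f\|/d$. Second, if $\sum f_j(s-q)^j$ is its Laurent series on a thin annulus $d'<|s-q|<d$, then $|f_j|d^j\le\|f\|$.

We have $\|A-B\|=|c|\,dD=d$. Some $p_k$ is at distance at least $L$ from $q$, so $\max(\|A\|,\|B\|)\ge d^3L>d$. Hence $\|A\|=\|B\|$, and $R=A/B$ satisfies
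\[ \|R-1\|\le\delta^2/d^2<1,\qquad\|R'/R\|\le\delta^2/d^3 . \]
The coefficients of $(s-q)^{-1}$ and $(s-q)^{-2}$ in $R'/R=\sum\eps_k/(s-p_k)$ give
\[ \Big|\sum_I\eps_k\Big|\le\delta^2/d^2<1,\qquad\Big|\sum_I\eps_k(p_k-q)\Big|\le\delta^2/d<\delta . \]
The first sum is an integer, so it is zero. This proves the first two parts of (\ref{res}). Since $I$ is balanced, $\|\prod_I(s-p_k)^{\eps_k}-1\|<1$. Therefore $\|\prod_{k\notin I}(s-p_k)^{\eps_k}-1\|<1$ as well. This last function has no pole in $|s-q|<d$, and its constant coefficient gives the third part.

\lead{Sorting the Eight Points} Put $d_k=\min(|p_k-s_+|,|p_k-s_-|)$ and $J=\{k:d_k>D\}$. The set $J$ is a cluster, since $x_k\approx1$ on it.

Suppose that $D\le\delta$. Then the entries of $p-s_+\mathbf 1$ outside $J$ have size at most $\delta$. By (\ref{bal}), $|\sum_J\eps_k(p_k-s_+)|\le\delta$, and (\ref{clus}) finishes the proof.

Suppose that $D>\delta$, and put $J_\pm=\{k:|p_k-s_\pm|\le\delta\}$. The circuits outside $J$, $J_+$ and $J_-$ are those with $\delta<d_k\le D$. They are partitioned into the clusters $I_k=\{k':|p_{k'}-p_k|<d_k\}$. By (\ref{res}) with $q=p_k$ and $d=d_k$, each $I_k$ is balanced and has $|\sum_{I_k}\eps p|\le\delta$. By (\ref{clus}), its indicator vector lies in $\Pi'$, and the restriction of $p$ to it is within $\delta$ of $\Pi'$.

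Now apply (\ref{res}) with $q=s_+$ and $d=D$. The set $I_+=\{k:|p_k-s_+|<D\}$ is balanced. Since $R(s_+)=1$, we have $\prod_{I_+}(s_+-p_k)^{\eps_k}\approx1$. We also have $\prod_{I_+}(s_--p_k)^{\eps_k}\approx1$, because $s_--p_k\approx s_--s_+$ on $I_+$. So the indicator vector of $I_+$ lies in $\Pi'$. But $I_+$ is the disjoint union of $J_+$ and some of the $I_k$. Hence $J_+$ is balanced, and its indicator vector lies in $\Pi'$. The restriction of $p$ to $J_+$ is within $\delta$ of $s_+$ times this vector, and $|\sum_{J_+}\eps p|\le\delta$. The same holds for $J_-$.

Finally, (\ref{bal}) now gives $|\sum_J\eps p|\le\delta$, and (\ref{clus}) takes care of the restriction of $p$ to $J$.
\qed

We need a version of this for all places of a number field, including the archimedean ones.

\begin{lemma}\label{integral}
For each $m\in\Z^n$ one can compute a constant $C_m$ and constants $\gamma_v\ge0$, one for each place of $\Q$ and almost all zero, with the following property. Let $l\in\cX(\Qb)$, let $|\cdot|_v$ extend a standard absolute value of $\Q$, and let $g\ge0$. If
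\[ |z^\chi-1|_v\ge e^{-g}\quad\text{for all }\chi\in\cS\text{ with }\chi\cdot m\ne0, \]
then $\log^+|m\cdot l|_v\le C_m\,g+\gamma_v$.
\end{lemma}
\proof
Consider the functions $f_\chi=1/(z^\chi-1)$, for $\chi\in\cS$ with $\chi\cdot m\ne0$, on the open subset of $\cX$ where all of them are defined. We claim that on each $\Q$-irreducible component of this set, $m\cdot l$ is integral over the $\Q$-algebra generated by the $f_\chi$.

If not, the valuative criterion for integrality over a Noetherian ring gives a non-archimedean absolute value on the function field, trivial on $\Q$, with all $|f_\chi|\le1$ and $|m\cdot l|>1$. Extend it to an algebraic closure, and apply lemma \ref{flat} to each of the $t$ factors. We find that $l$ is within distance $1$ of the span of the $\chi\in\cS$ with $|z^\chi-1|<1$. All of these are orthogonal to $m$. So $|m\cdot l|\le1$, a contradiction.

Thus $m\cdot l$ satisfies a monic equation whose coefficients are polynomials over $\Q$ in the $f_\chi$. Such an equation can be found by search. The usual bound for the roots of a monic polynomial gives the lemma.
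\qed

\section{Derivation of Theorem \ref{main}}\label{der}

We will discover the relations of a maximal null subvariety one at a time. In sections \ref{fib}--\ref{deg} we fix a subgroup $\Lambda_0\subset\Z^n$, which stands for the relations found so far. Let $\cX_0\subset\cX$ be the set where $z^\chi=1$ for all $\chi\in\Lambda_0$. Choose a linear map $\lambda$ on $\CC^n$ with integer matrix and with kernel $\CC\Lambda_0$. The constants implied by $\ll$ and $O$ are effectively computable from $t$, the signs, $\Lambda_0$ and $\lambda$.

We write $h(y)=\sum_v\log^+\max_i|y_i|_v$ for the absolute logarithmic height of an algebraic vector or number $y$. All sums over the places of a number field carry the usual weights (see \cite{BG}). The covolume of a subgroup $\Lambda\subset\Z^n$ in its real span is $N(\Lambda)\ge1$.

To measure degrees, we embed $\cX$ as a closed subset of an affine space whose coordinates include the $l_e$ and the $z_e^{\pm1}$. By B\'ezout's inequality, if we cut $\cX$ by hypersurfaces of degrees $d_i\ge1$, then the degrees of the resulting irreducible components add up to $\ll\prod d_i$.

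\subsection{The Fibers of $\lambda$}\label{fib}

\begin{lemma}\label{fiber}
Let $y$ be algebraic, and let $F$ be an irreducible component of $\cX_0\cap\lambda^{-1}(y)$.
\begin{enumerate}
\item $\Gamma(F)$ belongs to a computable finite list that does not depend on $y$.
\item $F\subset\CC\Gamma(F)$.
\item For $\chi\in\Gamma(F)$, the value of $z^\chi$ on $F$ has height $\ll|\chi|(1+h(y))$.
\end{enumerate}
\end{lemma}
\proof
Let $\overline F$ be the normalization of the projective closure of $F$. Each prime divisor of $\overline F$ gives a vector $(\operatorname{ord}z_e)\in\Z^n$, and $\Gamma(F)$ consists of the integer vectors orthogonal to all of these. Their entries have size at most $\deg F\ll1$. This proves the first part.

Let $l_0\in F$. On $F$ we have $l-l_0\in\CC\Lambda_0$, and $\chi\cdot d\log z=0$ for $\chi\in\Lambda_0$. So (\ref{sch}) gives $l_0\cdot d\log z=0$ on $F$. Taking residues, we see that $l_0$ is orthogonal to all the vectors $(\operatorname{ord}z_e)$. This proves the second part.

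By the first part, it suffices to prove the third for one fixed $\chi$. By generic smoothness, we can partition $\cX_0$ into finitely many locally closed sets $Y$ over $\Qb$, on each of which $\lambda$ is a smooth map onto a variety. One of them meets $F$ in a dense set, and then $F\cap Y$ is a component of the smooth variety $Y\cap\lambda^{-1}(y)$. So the value $\tau$ of $z^\chi$ on $F$ is a critical value of $z^\chi$ on $Y\cap\lambda^{-1}(y)$. The pairs $(y,\tau)$ with this last property form a constructible set over $\Qb$, and it has finitely many points over each $y$. Elimination therefore produces finitely many polynomials $G(y,\tau)$ such that, for each pair in this set, one of the $G(y,\cdot)$ is nonzero and vanishes at $\tau$. Hence $h(\tau)\ll1+h(y)$.
\qed

\subsection{The Height Bound}\label{hei}

\begin{lemma}\label{height}
There is a constant $C_1\ll1$ with the following property. Let $l\in\cX(\Qb)$, and let $\Lambda$ be a group with $\Lambda_0\subset\Lambda\subset\Lambda(l)$ and $l\in\CC\Lambda$. Suppose that every $\chi\in\Lambda(l)$ with $|\chi|\le C_1$ lies in $\Lambda_0$. Then
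\[ h(\lambda(l))\ll1+\log N(\Lambda). \]
\end{lemma}
\proof
Put $y=\lambda(l)$ and $N=N(\Lambda)$, and evaluate $z$ at $l$. Let $F$ be a component of $\cX_0\cap\lambda^{-1}(y)$ through $l$, and put $\Gamma=\Gamma(F)\supset\Lambda_0$. By lemma \ref{fiber}, $l$ lies in the complex span of $W=\Q\Lambda\cap\Q\Gamma$. The space $W$ has a basis of height $\ll1+\log N$.

The function $\chi\mapsto h(z^\chi)$ extends to a seminorm $H$ on $\R^n$. It vanishes on $\R\Lambda$, and lemma \ref{fiber} gives
\begin{equation}\label{semi}
H(\chi)\ll|\chi|(1+h(y))\qquad(\chi\in\R\Gamma).
\end{equation}

For $S\subset\cS$, let $M_S$ be the group generated by $S$ and $\Lambda_0$. Call $S$ \emph{good} if $\Q M_S\cap W=\Q\Lambda_0$, and \emph{bad} otherwise. The empty set is good. For bad $S$, put
\[ g_v(S)=\log^+\frac1{\max_{\psi\in S}|z^\psi-1|_v}. \]

\lead{Bad Sets Contribute Little} Let $\eta>0$, and let $S$ be bad. The group $M=M_S\cap\Gamma$ belongs to a finite list, and it contains some $\chi_0\in\Lambda$ outside $\Q\Lambda_0$. Project $M$ orthogonally along $\R\Lambda_0$, and apply Minkowski's theorem to a long cylinder of radius $\eta$ around the image of $\R\chi_0$. We get a vector $\chi\in M$ outside $\Q\Lambda_0$ that is within $\eta$ of $\R\Lambda_0+\R\chi_0$. Its length is at most a constant $C_1(\eta)$ that does not depend on $\chi_0$.

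Take $C_1=C_1(\eta)$. By hypothesis $z^\chi\ne1$, and by (\ref{semi}) we have $h(z^\chi)\ll\eta(1+h(y))$. Now $z^\chi$ is a monomial in the $z^\psi$, $\psi\in S$, with exponents bounded in terms of $\eta$. So $g_v(S)\le\log^+|z^\chi-1|_v^{-1}$ at the finite places, and the same holds up to $O_\eta(1)$ at the infinite ones. Since $h(1/(z^\chi-1))\le h(z^\chi)+\log2$, we can sum over $v$. Let $g_v$ be the largest $g_v(S)$ over the bad sets $S$, or $0$ if there are none. We obtain
\begin{equation}\label{gcd}
\sum_vg_v\le C_2\,\eta\,(1+h(y))+O_\eta(1),
\end{equation}
where $C_2$ does not depend on $\eta$.

\lead{Good Sets Control $y$} For each $S$, fix an integer basis of $M_S^\perp$. If $S$ is good, then the common kernel on $W$ of these basis vectors is $\Q\Lambda_0$. So on $W$ each coordinate of $\lambda$ is a rational linear combination of them. By Cramer's rule, we can take the coefficients to have height $\ll1+\log N$.

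At a place $v$, the set
\[ S_v=\{\psi\in\cS:\ |z^\psi-1|_v<e^{-g_v}\} \]
is good, since otherwise we would have $g_v(S_v)>g_v$. Let $m$ be in our basis of $M_{S_v}^\perp$. Every $\psi\in\cS$ with $\psi\cdot m\ne0$ lies outside $S_v$. So lemma \ref{integral} gives $\log^+|m\cdot l|_v\le C_mg_v+\gamma_v$. Only boundedly many vectors $m$ and coefficients occur as $v$ varies. Summing over $v$, we get
\[ h(y)\le C_3\sum_vg_v+O(1+\log N), \]
where $C_3$ does not depend on $\eta$. Now use (\ref{gcd}) with $\eta=1/(2C_2C_3)$.
\qed

\subsection{The Next Relation}\label{deg}

We use the following theorem of Delsinne \cite{Del} (see also \cite[Th\'eor\`eme 3.5]{CL}). For $d\ge1$ and $\eta>0$ there is an effectively computable $c(d,\eta)>0$ such that any multiplicatively independent $\tau_1,\dots,\tau_d\in\Qb^{\,*}$ satisfy
\begin{equation}\label{dels}
h(\tau_1)\cdots h(\tau_d)\ \ge\ c(d,\eta)\,[\Q^{\rm ab}(\tau_1,\dots,\tau_d):\Q^{\rm ab}]^{-1-\eta}.
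\end{equation}

\begin{lemma}\label{next}
There is a computable constant $C(\Lambda_0)$ such that, if $Z$ is a maximal null subvariety with $\Lambda(Z)\supsetneq\Lambda_0$, then $\Lambda(Z)\setminus\Lambda_0$ contains a vector of length at most $C(\Lambda_0)$.
\end{lemma}
\proof
Put $\Lambda=\Lambda(Z)$ and $N=N(\Lambda)$. We may assume that $\Lambda\setminus\Lambda_0$ has no vector of length at most $C_1$. We will show that $N\ll1$. Then $\Lambda$ has a basis of bounded length, and one of its members lies outside $\Lambda_0$.

\lead{The Heights} Each $\chi\notin\Lambda_0$ with $|\chi|\le C_1$ has $z^\chi\ne1$ on a dense open subset of $Z$. By lemma \ref{height}, $h(\lambda(l))\ll1+\log N$ at all algebraic points of a dense open subset of $Z$. A nonconstant function would take all but finitely many algebraic values there. So $\lambda$ is constant on $Z$, with value $y$ of height $\ll1+\log N$.

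Let $F$ be a component of $\cX_0\cap\lambda^{-1}(y)$ that contains $Z$, and let $l_0\in Z$. By lemma \ref{fiber}, $l_0$ lies in the span of $\Lambda\cap\Gamma(F)$. This group contains $\Lambda_0$ and is contained in $\Lambda(F)$. Since $F\subset l_0+\CC\Lambda_0$, it follows that $F$ is null. By maximality, $Z=F$. So $\Gamma=\Gamma(Z)$ belongs to a finite list. With $H$ the height seminorm at any algebraic point of $Z$, we have
\begin{equation}\label{hz}
H(\chi)\ll|\chi|(1+\log N)\qquad(\chi\in\R\Gamma).
\end{equation}

\lead{The Degree} Let $r$ be the rank of $\Lambda$. By Minkowski's second theorem there are independent $\chi_1,\dots,\chi_r\in\Lambda$, in order of increasing length, with $\prod|\chi_i|\ll N$. Let $j$ be least such that $Z$ lies in the span of $\chi_1,\dots,\chi_j$. We have $j\ge1$, since $0\notin\cX$. Consider
\[ Y=\{\,l\in\cX:\ l\in\CC\chi_1+\dots+\CC\chi_j,\quad z^{\chi_1}=\dots=z^{\chi_{j-1}}=1\,\}, \]
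and let $Z'$ be a component of $Y$ that contains $Z$. On $Z'$ write $l=\sum_{i\le j}f_i\chi_i$. The function $f_j$ is not identically zero, and (\ref{sch}) reads $f_j\,d\log z^{\chi_j}=0$. So $z^{\chi_j}$ is constant on $Z'$, and it equals $1$ because $Z\subset Z'$. Thus $Z'$ is null, and $Z'=Z$.

The variety $Y$ is defined over $\Q$, and it has $\ll\prod_{i<r}|\chi_i|\ll N^{1-1/n}$ components. This bounds the number of Galois conjugates of $Z$. Let $K$ be the field generated by the values on $Z$ of the $z^\chi$, $\chi\in\Gamma$. An automorphism that preserves $Z$ fixes $K$. Hence
\begin{equation}\label{degree}
D=[K:\Q]\ll N^{1-1/n}.
\end{equation}

\lead{The Comparison} The group $\Gamma/\Lambda$ embeds in $K^*$. Let $w$ be the order of its torsion subgroup. Then $K$ contains the $w$th roots of unity, so $[K\Q^{\rm ab}:\Q^{\rm ab}]\le D/\varphi(w)$, where $\varphi$ is Euler's function.

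The orthogonal projection of $\Gamma$ along $\R\Lambda$ is a lattice, of some rank $d$, with covolume $N(\Gamma)\,w/N\ll w/N$. Choose $\psi_1,\dots,\psi_d\in\Gamma$ whose projections realize its successive minima. The values $\tau_i$ of $z^{\psi_i}$ on $Z$ are multiplicatively independent. The seminorm $H$ vanishes on $\R\Lambda$. So (\ref{hz}), Minkowski's second theorem, and (\ref{dels}) with $\eta=1/n$ give
\[ \big(\varphi(w)/D\big)^{1+1/n}\ \ll\ \prod_{i=1}^dh(\tau_i)\ \ll\ (1+\log N)^n\,w/N . \]
For $d=0$ both inequalities hold with the empty product equal to $1$. Since $w\ll\varphi(w)^{1+1/n}$, we conclude from (\ref{degree}) that
\[ N\ll(1+\log N)^nD^{1+1/n}\ll(1+\log N)^nN^{1-1/n^2}. \]
Hence $N\ll1$.
\qed

\subsection{Proof of Theorem \ref{main}}\label{tree}

We build a tree of subgroups of $\Z^n$. The root is $0$, and the children of $\Lambda_0$ are the groups $\Lambda_0+\Z\chi$ with $\chi\notin\Lambda_0$ and $|\chi|\le C(\Lambda_0)$. Each vertex has finitely many children, and $\Z^n$ has no infinite ascending chain of subgroups. By K\"onig's lemma the tree is finite, and so it can be computed. Let $C(t)$ be the greatest length of a vector used in building it, over all choices of signs.

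If $Z$ is a maximal null subvariety, lemma \ref{next} lets us descend from the root through subgroups of $\Lambda(Z)$ until we reach $\Lambda(Z)$. So the set of null points of $\cX$ is the union of the $\cN(\Lambda)$ over the vertices $\Lambda$ of the tree. The tetrahedra in theorem \ref{main} give a point of one such $\cN(\Lambda)$. This $\Lambda$ consists of relations, it is generated by vectors of length at most $C(t)$, and its complex span contains $l$. Since $l$ is real, $l\in\R\Lambda$.
\qed

\section{The Size of the Families}

For each of the finitely many groups $\Lambda$ just found, the conditions $l\in\R\Lambda$ and $\Lambda\cdot\theta\subset\pi\Z$ define a closed semialgebraic set over $\Q$. Taking $t=2$ with opposite signs, and adding the equality of volumes, we get the first statement of theorem \ref{classes}. Taking $t=1$, we get all of theorem \ref{cube} except the dimension. The arcs and points can then be listed by cylindrical algebraic decomposition.

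\subsection{Proof of Theorem \ref{cube}}\label{dim}

Hill's families show that the dimension is at least one. Suppose that it is at least two. Then there are a connected smooth surface $\Sigma$ of similarity classes, a subspace $W\subset\R^6$, and an affine space $E=\theta_0+W^\perp$, such that $l\in W$ and $\theta\in E$ throughout $\Sigma$. A similarity class is determined by $l$ up to scale, and also by $\theta$. So $\dim W\ge3$ and $\dim E\ge2$, which leaves two cases.

\lead{Case 1, $\dim W=4$} Here $\Sigma$ fills an open subset of the plane $E$. A vector $\theta\in(0,\pi)^6$ belongs to a tetrahedron if and only if the corresponding Gram matrix of four unit normals is positive semidefinite of rank $3$ with a positive null vector. This is an open condition within the zero set of the Gram determinant, and by analyticity that determinant vanishes on all of $E$. So the angle vectors of tetrahedra in $E$ form a nonempty bounded open set $\Omega\subset E$. By the Schl\"afli formula $l\cdot d\theta=0$, we have $l\in W$ throughout $\Omega$.

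Let $v_i$ be the indicator vector of the three edges at vertex $i$. The solid angle at this vertex is the affine function $\omega_i=2\pi-v_i\cdot\theta$. We claim that at least two of the four $\omega_i$ vanish at each boundary point of $\Omega$.

Approach the boundary point by tetrahedra of diameter $1$ whose vertices and edge directions converge. The limit is planar. Note that $\omega_i\to0$ if the three limiting directions at vertex $i$ are linearly dependent and lie in an open half space.

Suppose that three vertices coincide in the limit, and let $i$ be the fourth. Then $\omega_i\to0$ and $l\to v_i$. So $v_i\in W$, and $\omega_i$ is constant on $E$, which is impossible. Thus at most two vertices meet at any point.

If vertex $i$ is the only vertex at an extreme point of the limit, then $\omega_i\to0$. When the limit is two-dimensional, there are at least two such vertices. When the limit is a segment, each end supplies a vertex with $\omega_i\to0$. Indeed, suppose that two vertices meet at that end. At each of them, two of the limiting directions point along the segment. The two remaining directions are opposite to each other, so at least one of them does not point straight out of the segment. This proves the claim.

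It follows that $\Omega$ is open and closed in the convex set $\{\theta\in E:\text{all }\omega_i>0\}$, and so equals it. Thus $\Omega$ is a bounded convex polygon. It has at least three sides, and at least two of the $\omega_i$ vanish identically on each side. But each $\omega_i$ can vanish on only one side, and there are only four of them. This is a contradiction.

\lead{Case 2, $\dim W=3$} Here the cone over $\Sigma$ is open in $W$. Let $\Omega$ be the connected component containing it of the set of length vectors of tetrahedra in $W$. By analyticity, $\theta\in E$ throughout $\Omega$. Define a linear form $\mu$ on $W$ by
\begin{equation}\label{mu}
\pi\mu(l)=l\cdot\theta^*\qquad(l\in W,\ \theta^*\in E).
\end{equation}
The right side does not depend on the choice of $\theta^*$.

The mean width of a convex polyhedron is $\sum l_e\theta_e/4\pi$, so on $\Omega$ it equals $\mu/4$. Project a tetrahedron to a line. The projected edges of a triangle have total length at most twice the width, and those of a quadrilateral have total length at least twice the width. Both inequalities are strict for an open set of lines. Averaging over lines halves each edge length, so on $\Omega$ we have
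\[ \alpha_i:=\mu-a_i>0\quad(1\le i\le4),\qquad\beta_j:=b_j-\mu>0\quad(1\le j\le3). \]
By (\ref{bal}), these seven linear forms satisfy
\begin{equation}\label{sum}
\sum\alpha_i+\sum\beta_j=\mu .
\end{equation}
They determine $l$, so the cone in $W$ where they are all positive has at least three facets.

A boundary point of $\Omega$ is a planar configuration. Suppose that none of its faces is degenerate. Then $\theta$ tends there to $\pi u_k$, where the circuit $k$ bounds the convex hull. By (\ref{mu}) we would have $\mu=p_k$ on all of $W$, which is false. So a triangle inequality becomes an equality, and hence some $\alpha_i$ and some $\beta_j$ both vanish. It follows that $\Omega$ is the whole cone, and that some $\alpha_i$ and some $\beta_j$ vanish identically on each facet. Since there are only three $\beta_j$, there are exactly three facets. We renumber the $a_i$ so that $\alpha_j$ is a positive multiple of $\beta_j$ for $j=1,2,3$.

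Let $l^*$ be an interior point of the facet $\beta_1=0$. There $\Delta=0$, and $\mu=a_1=b_1$ is a root of $A-B$. If $c$ were zero we would have $A=B$, although $b_2$ exceeds every $a_i$. So $c>0$ and $\mu$ is a double root. Dividing $A-B$ by $s-\mu$ and setting $s=\mu$, we find
\begin{equation}\label{prod}
\alpha_2\alpha_3\alpha_4=\mu\beta_2\beta_3\qquad\text{at }l^*.
\end{equation}
In particular $\alpha_4(l^*)>0$.

Now let $l\to l^*$ in $\Omega$. The function $\operatorname{Re}s_+-\mu$ is rational in $l$, regular at $l^*$, and zero on the facet, so it is $O(\beta_1)$. On the other hand
\[ |s_+-\mu|^2=\frac{A(\mu)-B(\mu)}c\ \ge\ \frac{\mu\beta_1\beta_2\beta_3}c . \]
So $\operatorname{Im}s_+$ tends to $0$, but is at least a constant times $\sqrt{\beta_1}$. Hence $\phi_k\to\pi/2$ for the circuits with perimeters $a_1$ and $b_1$, and the other five coefficients in (\ref{angles}) tend to $0$. By (\ref{mu}), $\mu=(a_1+b_1)/2$ on $W$. That is, $\alpha_1=\beta_1$.

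In the same way $\alpha_2=\beta_2$ and $\alpha_3=\beta_3$. Then (\ref{prod}) gives $\alpha_4=\mu$ at $l^*$. Since $\beta_2(l^*)>0$, this contradicts (\ref{sum}).
\qed

\subsection{Proof of Theorem \ref{classes}}\label{rig}

\begin{lemma}\label{curve}
An irreducible curve $Y\subset\cT$ with $Y\subset\CC\Gamma(Y)$ is null.
\end{lemma}
\proof
Let $m\in\Q^6$ be orthogonal to $\Lambda(Y)$. We must show that $m\cdot l=0$ on $Y$. Let $q$ be a point of the smooth projective model of $Y$, and let $|\cdot|_q$ be the corresponding absolute value on the function field. Let $\Pi_q$ be the $\Q$-span of the $\chi\in\cS$ with $z^\chi(q)=1$.

A constant function that equals $1$ at $q$ equals $1$ everywhere, so $\Pi_q\cap\Q\Gamma(Y)\subset\Q\Lambda(Y)$. Hence we can write $m=m_1+m_2$ with $m_1\perp\Pi_q$ and $m_2\perp\Gamma(Y)$. By hypothesis $m_2\cdot l=0$, so lemma \ref{flat} gives
\[ |m\cdot l|_q=|m_1\cdot l|_q\le\big(\max_e|l_e|_q\big)^{-1/2}\le1 . \]
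Thus $m\cdot l$ has no poles, and it vanishes wherever $l$ has a pole. Since $l$ is not constant, $m\cdot l=0$.
\qed

Let $T'$ be a tetrahedron that is not rectifiable, and let $l'\in\cT$ be its point. Take $t=2$ with opposite signs. Distinct tetrahedra scissors congruent to $T'$ give distinct points of the sets
\[ \{\,l\in\cT:\ (l,l')\in\cN(\Lambda)\,\}, \]
where $\Lambda$ runs over the tree of section \ref{tree}. By B\'ezout's inequality, the total number of irreducible components of these sets has a computable bound that does not depend on $l'$. So it suffices to show that none of them contains an irreducible curve $Y$.

Suppose that one does. For $(\chi,\chi')\in\Lambda$, the function $z^\chi$ is constant on $Y$. Hence $Y\subset\CC\Gamma(Y)$, and by lemma \ref{curve} every point $l\in Y$ is null. The tensor $\sum l_e\otimes z_e$ vanishes both for $l$ and for $(l,l')$, so it vanishes for $l'$. This says that $T'$ is rectifiable, a contradiction.
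\qed

\section{Questions}

\noindent{\bf Question 1:} What is the list in theorem \ref{cube}? In particular, is every one-parameter family obtained by Regge symmetries from those of Hill and of Chentouf and Sun? For families, the height argument of section \ref{hei} can be run in a function field, where the constants should be far smaller.

\lead{Question 2} Does theorem \ref{main} hold without the hypothesis of equal volumes? That would extend it to all polyhedra with a bounded number of faces. We used the hypothesis to place all the tetrahedra in $\cT$ with a single scale factor, so that lemma \ref{flat} applies to them simultaneously.

\lead{Question 3} What is the best constant in theorem \ref{classes}? Is there a similar bound for compact hyperbolic tetrahedra?

\end{document}
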